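\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\coeff}{\on{coeff}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\hgt}{\on{ht}}
\newcommand{\sotimes}{\overset{!}{\otimes}}
\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}
\newcommand{\bK}{\mathbb K}\newcommand{\bP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sA}{\mathcal A}\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}
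\newcommand{\sH}{\mathcal H}\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}

\begin{document}

\title{Non-vanishing of geometric Whittaker coefficients\\ with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-zero cuspidal sheaf on the moduli stack of $G$-bundles on a
curve, with level structure along an arbitrary effective divisor, has a non-zero
Whittaker coefficient. Here $G$ is any reductive group. The sheaf may be a
$D$-module in characteristic zero or a constructible $\ell$-adic sheaf in any
positive characteristic, twisted or not. The Whittaker character may be
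prescribed, and coefficients of bounded conductor suffice. This extends a theorem
of F\ae rgeman and Raskin on unramified $D$-modules.

The proof uses neither singular support nor Hecke functors. It rests on the
non-vanishing of an Euler class on a space of stable maps to a flag bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A question about cusp forms}

\subsubsection{}
Let $F$ be a global field and $G$ a split reductive group with maximal unipotent
subgroup $N$. Given a non-degenerate character $\psi$ of
$N(F)\backslash N(\bA_F)$, an automorphic form $\phi$ has a Whittaker function
\begin{equation}\label{eq:classical}
W_\phi(g)=\int_{N(F)\backslash N(\bA_F)}\phi(ng)\,\psi(n)^{-1}\,dn .
\end{equation}
For $GL_n$, a cusp form can be rebuilt from $W_\phi$, however ramified it is. For
other groups there are non-zero cusp forms with $W_\phi=0$ for every $\psi$, such
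as those of Howe and Piatetski-Shapiro \cite{HPS}.

\subsubsection{}
F\ae rgeman and Raskin \cite{FR} showed that this does not happen for everywhere
unramified automorphic $D$-modules. Their theorem is one of the inputs to the proof
of the geometric Langlands conjecture \cite{GLC}.

The examples of \cite{HPS} are ramified, so one may ask whether the phenomenon
returns for sheaves once level structure is allowed, or in positive characteristic.
We show that it does not.

\subsection{The geometric setting}

\subsubsection{Notation}
Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically
closed field $k$. Let $G$ be a connected reductive group, with Borel subgroup
$B=TN$ and simple roots $\alpha_i$, $i\in I$. Fix an effective divisor $D_0$ on
$X$, possibly zero or non-reduced. Let $\Bun_G^{D_0}$ be the stack of pairs
$y=(P,\tau)$, where $P$ is a $G$-bundle and $\tau$ trivializes $P|_{D_0}$.

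The word \emph{sheaf} has one of the following two meanings.
\begin{itemize}
\item[(dR)] $\on{char}k=0$, and a sheaf is an arbitrary complex of $D$-modules.
\item[(\'et)] $\on{char}k>0$, and a sheaf is a $\overline{\mathbb Q}_\ell$-complex
that is constructible on every quasi-compact open substack. Here
$\ell\neq\on{char}k$, and there is no other restriction on the characteristic.
\end{itemize}
We also allow \emph{twisted} sheaves (\S\ref{ss:twist}), which include $D$-modules
at any Kac--Moody level.

\subsubsection{Coefficients}
Let $y=(P,\tau)$ be a geometric point and $P_B$ a reduction of $P$ to $B$. Let
$\sN\subset\on{Aut}(P)$ be the unipotent group scheme defined by $P_B$, and
$\sN(-D_0)$ its congruence subgroup of level $D_0$. Twisting $y$ by a torsor gives
a map
\[
p:\Bun_{\sN(-D_0)}\to\Bun_G^{D_0}.
\]
Let $L_i$ be the line bundle induced from $P_B$ by $\alpha_i$. By Serre duality, a
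tuple $f=(f_i)$ with $f_i\in H^0(X,L_i^{-1}\otimes\Omega(D_0))$ gives a function
$\psi_f:\Bun_{\sN(-D_0)}\to\bA^1$. We set
\[
\coeff_{y,P_B,f}(\sF)=C\big(\Bun_{\sN(-D_0)},\,p^!\sF\sotimes\psi_f^!(\exp)\big).
\]

Fix non-zero rational $1$-forms $\theta=(\theta_i)_{i\in I}$ on $X$; this is the
geometric form of the choice of $\psi$. We say that $f$ has \emph{type $\theta$} if
it becomes $\theta$ under some rational trivialization of the $T$-bundle induced
from $P_B$. The coefficients of type $\theta$ correspond to the values of
\eqref{eq:classical} for the single character $\psi$.

\subsubsection{Statement of the main result}

\begin{introthm}\label{it:main}
Let $\sF$ be a non-zero cuspidal sheaf on $\Bun_G^{D_0}$, twisted or not. For every
$\theta$ there is a geometric point $(y,P_B,f)$, with $f$ of type $\theta$, such
that
\[
\coeff_{y,P_B,f}(\sF)\neq0 .
\]
\end{introthm}

For $D_0=0$ and untwisted $D$-modules, this is Theorem A of \cite{FR}; see
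Remark \ref{r:compare}.

\subsubsection{A refinement}
Define the \emph{height} of $P_B$ by $\hgt(P_B)=-\deg\on{Lie}\sN$. Recall that the
connected components $\Bun_G^\gamma$ of $\Bun_G$ are indexed by
$\gamma\in\pi_1(G)$. We prove the following stronger statement.

\begin{introthm}\label{it:sturm}
For each $\gamma\in\pi_1(G)$ there is an integer $m$, depending only on $G$, $X$,
$D_0$, $\theta$ and $\gamma$, with the following property. Let $\sF$ be a cuspidal
sheaf, twisted or not. Let $y=(P,\tau)$ be a geometric point with
$P\in\Bun_G^\gamma$ and $y^!\sF\neq0$. Then, after an extension of the field of
definition of $y$, there are a reduction $P_B$ of $P$ with $\hgt(P_B)\le m$ and an
$f$ of type $\theta$ such that $\coeff_{y,P_B,f}(\sF)\neq0$.
\end{introthm}

The bundles $P$ that occur here form a bounded family (Lemma \ref{l:support}).
Thus on each component a family of coefficients of finite type detects all cuspidal
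sheaves. This is a geometric counterpart of the Sturm bound for modular forms.

\subsubsection{}
If we admit degenerate characters, no hypothesis on the sheaf is needed.

\begin{introcor}\label{ic:ext}
Let $\sF$ be any non-zero sheaf on $\Bun_G^{D_0}$, twisted or not. Then
$\coeff_{y,P_B,f}(\sF)\neq0$ for some geometric point $(y,P_B,f)$, where some of
the $f_i$ are allowed to vanish.
\end{introcor}

\subsection{Relation to earlier work}

\subsubsection{}
For $GL_n$ one can imitate the classical Fourier expansion along the mirabolic
subgroup; see \cite{Be}. For general $G$, the proof in \cite{FR} uses the spectral
decomposition of the automorphic category to reduce to sheaves with nilpotent
singular support, and then argues microlocally.

\subsubsection{}
The following later results are the closest to ours.
\begin{itemize}
\item Bogdanova \cite{Bo} proves non-vanishing for unramified twisted $D$-modules
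with nilpotent singular support, for adjoint $G$ at rational level. Her extension to
all twisted $D$-modules assumes a conjectural spectral action. At irrational level,
an unramified quantum Langlands equivalence for simple $G$ is given in the preprint
\cite{OA1}.
\item In positive characteristic, unramified sheaves with nilpotent singular
support are described spectrally by Gaitsgory and Raskin \cite{GR}, whose result is
completed in the preprint \cite{OA2}. Both restrict the characteristic.
\item Taylor \cite{Ta} describes the kernel of \emph{local} Whittaker averaging on
Betti automorphic sheaves, at unramified and tamely ramified points. A Langlands
functor with Iwahori level structure is discussed by Nam \cite{Nam}.
\end{itemize}
We know of no earlier non-vanishing theorem for general $G$ that allows wild
ramification, or $\ell$-adic sheaves with arbitrary singular support. None of the
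results just listed is used below.

\subsubsection{What is not proved}
In the unramified case, \cite[Theorem B]{FR} gives conservativity on the whole
tempered category, which is larger than the cuspidal one. We do not prove a ramified
version of that statement. Nor do we prove that the coefficient functors are fully
faithful on cuspidal sheaves.

\subsection{Outline of the argument}

\subsubsection{A model case}
Let $\sF$ be a sheaf on $\bA^2$ whose cohomology along every line through the origin
vanishes. Then the pullback of $\sF$ to the blow-up of the origin has no cohomology.
The Euler class of the normal bundle $\sO(-1)$ of the exceptional curve acts on
$H_*(\bP^1)\otimes 0^!\sF$, and this action factors through the cohomology just
mentioned. So $0^!\sF=0$. The corresponding statement for functions on
$\mathbb F_q^2$ is false.

\subsubsection{}
We apply the same reasoning at a point $y=(P,\tau)$. The lines are replaced by the
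hypersurfaces $\{\psi_f=0\}\subset\Bun_{\sN(-D)}$, for a large divisor $D$. A
cuspidal sheaf without Whittaker coefficients has no cohomology along any of them.
The projective line is replaced by a projective variety $Q$ that parametrizes pairs
$(P_B,[f])$, where $P_B$ may degenerate to a stable map. It is then enough to find a
$Q$ on which the relevant Euler class is non-zero.

This is Theorem \ref{t:euler}. It is a numerical statement, so we may deform to
characteristic zero and to a generic bundle. There a generic Higgs field gives a
section of the dual of the normal bundle, whose zeros are the reductions that put
the Higgs field in Kostant form. Such reductions exist by Tsen's theorem. If their
height is minimal, the section has no zeros on the boundary, and its zero locus has
the expected dimension.

\subsubsection{Origins of the ideas}
The Euler class argument is modelled on the way the skyscraper sheaf splits off from
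the Springer sheaf \cite{BM}. Blow-ups at the origin also appear in Beraldo's
treatment of $GL_n$ \cite{Be}. Reductions in Kostant form are the Higgs analogues of
the generic opers of Arinkin \cite{Ar} and of Beraldo--Kazhdan--Schlank \cite{BKS};
the latter use Tsen-type estimates for classical groups. Stable maps were used to
compactify $\Bun_B$ by Campbell \cite{Ca}. Excluding bubbles by minimality of the
degree is a standard device in Gromov--Witten theory, as in the theorem of Koll\'ar
and Ruan on uniruled varieties \cite{Kol}. A minimal degree is also chosen in
\cite{Bo}.

\section{Notation}

In this section we fix conventions and record some standard facts. For a torus the
coefficients are just the fibers of the sheaf, so we assume that $G$ is not a torus.

\subsection{Sheaves}\label{ss:sheaves}

\subsubsection{}
A \emph{geometric point} is a point over an algebraically closed extension of the
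base field. We extend scalars without changing notation. We write $C(\sY,-)$ for
$*$-pushforward to the point and $\omega_\sY$ for the dualizing complex. We write
$\exp$ for the exponential $D$-module, or an Artin--Schreier sheaf, on $\bA^1$.

\subsubsection{}
We only push forward along maps of finite type whose fibers have unipotent
stabilizers. For these, $*$-pushforward commutes with $!$-pullback and satisfies the
projection formula for $\sotimes$. See \cite{DG} for (dR); in (\'et) these are the
Verdier duals of the usual statements.

A sheaf is zero if its $!$-fibers at all geometric points vanish. We obtain the
\emph{fiber principle}: if $\sY\to\sZ$ is such a map and $C(\sY_z,\sF)=0$ for all
geometric points $z$ of $\sZ$, then $C(\sY,\sF)=0$. Restriction to $\sY_z$ always
means $!$-restriction.

\subsection{Lie theory}

Fix a pinning of $G$. It gives a homomorphism $N\to\prod_{i\in I}\bG_a$. Put
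$n=\dim N$ and $r=\dim T$, so that $\dim G=2n+r$.

For a $B$-bundle $P_B$ we write $P_T$ and $P$ for the induced bundles, and
$\fn\subset\fg_P$ for $\on{Lie}\sN$. There is a surjection
$\fn\to\bigoplus_iL_i$. Since $\fn$ is a subbundle of $\fg_P$, the heights of the
reductions of a fixed $P$ are bounded below.

\subsection{Congruence group schemes}\label{ss:dil}

Let $H$ be a smooth affine group scheme over a base carrying an effective Cartier
divisor $D$. We write $H(-D)$ for the dilatation of $H$ along the identity section
over $D$; see \cite{MRR}. It is smooth and affine, with Lie algebra
$(\on{Lie}H)(-D)$. The construction preserves closed embeddings and commutes with
flat base change. Over $X$, an $H(-D)$-torsor is the same as an $H$-torsor
trivialized along $D$.

Stacks of torsors under smooth affine group schemes on proper flat families of
curves are algebraic \cite{HR}. They are smooth over the base, because $H^2$
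vanishes on a curve. Suppose the group scheme is an iterated extension of vector
groups, as $\sN(-D)$ is. Then the stack is of finite type, and it is a tower of
fibrations with fibers of the form $\bA^a\times B\bG_a^b$.

\subsection{Characters}

\subsubsection{}
A \emph{character} of $P_T$, or of $P_B$, is a tuple $f=(f_i)$ of rational sections
of the line bundles $L_i^{-1}\otimes\Omega$. It is \emph{degenerate} if some $f_i$
is zero. For a non-zero constant $c$ there is an element $t\in T$ with
$\alpha_i(t)=c$ for all $i$. Hence
\begin{equation}\label{eq:scale}
(P_T,f)\simeq(P_T,cf).
\end{equation}
In particular, scaling preserves the property of having type $\theta$.

\subsubsection{}
Let $W=k$ in characteristic zero, and let $W$ be the ring of Witt vectors of $k$
otherwise. Let $K_0$ be its fraction field. Choose a lift of $X$ to a smooth
projective curve over $W$, and lifts of the $\theta_i$ to the local ring at the
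generic point of its closed fiber. We also use the split form of $G$ over $W$. The
notion of type $\theta$ then makes sense at every geometric point of $\on{Spec}W$.

\begin{lem}\label{l:type}
\begin{enumerate}
\item Having type $\theta$ is unaffected by an extension of algebraically closed
fields.
\item Let $R$ be a discrete valuation ring over $W$, and $\sO$ the local ring of
$X_R$ at the generic point of the closed fiber. Let $(P_T,f)$ be defined over $\sO$.
Suppose that its geometric generic fiber has type $\theta$ and that its closed fiber
is non-degenerate. Then its geometric closed fiber has type $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Trivialize $P_T$ generically, or over $\sO$ in case (2). Having type $\theta$ means
that the equations $\alpha_i(t)=f_i/\theta_i$ have a solution $t$ in $T$ over the
function field. For (1), spread out a solution over the larger field and specialize.

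For (2), the $f_i/\theta_i$ are units of $\sO$. After a finite extension of $R$,
there is a solution $t\in T(\on{Frac}\sO)$. Its valuation is a cocharacter $\mu$
orthogonal to all the $\alpha_i$. If $\varpi$ is a uniformizer of $R$, then
$t\mu(\varpi)^{-1}$ is a solution lying in $T(\sO)$. Reduce it modulo $\varpi$.
\end{proof}

\part{An Euler class}

In this part, $D$ is an effective divisor of degree $d\geq3$, with a fixed lift to
$W$. Put $\delta=\deg\Omega(D)=2g-2+d>0$. We call a $G$-bundle $P$ \emph{$D$-rigid}
if
\[
H^0(X,\fg_P(x-D))=0\quad\text{for all }x\in X.
\]
This is an open condition. It implies that $\fg_P^\vee\otimes\Omega(D)$ is globally
generated and has no $H^1$.

\section{Borel reductions of a generic Higgs bundle}\label{s:higgs}

In this section we work over $K_0$, so in characteristic zero. No sheaves are
involved.

\subsection{Formulation of the main result}\label{ss:higgs}

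\subsubsection{}
Fix $\gamma\in\pi_1(G)$. Let $\sH$ be the stack of pairs $(P,\varphi)$, where
$P\in\Bun_G^\gamma$ is $D$-rigid and $\varphi\in H^0(X,\fg_P^\vee\otimes\Omega(D))$.
It is defined and smooth over $W$. We assume that it is non-empty. Over $K_0$ it is
geometrically irreducible, and Riemann--Roch gives
\begin{equation}\label{eq:dimH}
\dim\sH=(g-1)\dim G+(\delta+1-g)\dim G=\delta\dim G .
\end{equation}

A reduction $P_B$ of $P$ is \emph{adapted} to $\varphi$ if the restriction
$\varphi|_\fn:\fn\to\Omega(D)$ factors through $\bigoplus_iL_i$. In this case
$\varphi|_\fn$ is a character of $P_B$.

Let $\sD$ be the stack over $K_0$ of pairs $(P_T,f)$, where $f$ is a non-degenerate
character with poles bounded by $D$. For an irreducible closed substack
$\Sigma\subset\sD$, put
\[
e(\Sigma)=\dim\Sigma-(g-1)\dim G-dn .
\]

\begin{prop}\label{p:higgs}
Let $(P,\varphi)$ be a geometric generic point of $\sH$, defined over a field $\bK$.
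\begin{enumerate}
\item For every adapted reduction, the character $\varphi|_\fn$ is non-degenerate.
\item There is an adapted reduction for which $\varphi|_\fn$ has type $\theta$.
\item For $\Sigma$ as above, the scheme of adapted reductions with
$(P_T,\varphi|_\fn)\in\Sigma$ has dimension at most $e(\Sigma)$.
\end{enumerate}
\end{prop}

\subsubsection{}\label{sss:m}
We define $m$ to be the least height of a reduction as in (2). By (1) and
Lemma \ref{l:type}, such a reduction over an extension of $\bK$ specializes to one
over $\bK$. So $m$ does not depend on the choice of geometric generic point.

\subsection{Proof of Proposition \ref{p:higgs}}

Identify $\fg^\vee$ with $\fg$ by an invariant form. We use Kostant's theorem
\cite{Kos} in the following form. For a non-degenerate character $f$ of
$\on{Lie}N$, the affine space $\{\xi\in\fg^\vee:\xi|_{\on{Lie}N}=f\}$ is a trivial
$N$-torsor over $\fg/\!/G$. This remains true over any base on which the $f_i$ are
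invertible.

\subsubsection{The discriminant}\label{sss:disc}
Let $\Delta$ be the invariant polynomial on $\fg$ that restricts to the product of
all roots on $\on{Lie}T$. Its zero divisor is reduced; see \cite[\S1.10]{Ngo}. The
bundle $\fg_P\otimes\Omega(D)$ is globally generated. By Bertini's theorem, the
section $\Delta(\varphi)$ is therefore non-zero and has only simple zeros.

\subsubsection{Proof of (1)}
Suppose that the $i$th component of $\varphi|_\fn$ vanishes. Then $\varphi$ lies in
the bundle of maximal parabolic subalgebras attached to $P_B$ and $i$. Let $\fu$ be
its nilradical and $\varphi_M$ the image of $\varphi$ in the Levi quotient. We have
\[
\Delta(\varphi)=\pm\,\Delta_M(\varphi_M)\cdot\det(\on{ad}\varphi|_{\fu})^2 .
\]
The determinant is a section of $\Omega(D)^{\otimes\on{rk}\fu}$, which has positive
degree, so it vanishes somewhere. This contradicts \S\ref{sss:disc}.

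\subsubsection{Proof of (2)}
The field $F=\bK(X)$ is $C_1$ by Tsen's theorem. So torsors under connected linear
algebraic groups over $F$ are trivial \cite[Theorem 1.9]{St}. Trivialize $P$ over
$F$. Then $\varphi$ becomes a regular semisimple element of
$\fg^\vee\otimes\Omega_F$.

By Kostant's theorem, there is an element $\varphi'\in\fg^\vee\otimes\Omega_F$ that
has the same invariants as $\varphi$ and restricts to $\theta$ on $\on{Lie}N$. The
transporter from $\varphi$ to $\varphi'$ is a torsor under a torus, so it has an
$F$-point. This gives a reduction of $P$ over $F$ with the required properties. It
extends to $X$ because $G/B$ is proper.

\subsubsection{Proof of (3)}
Let $\sA=\bigoplus_{j=1}^rH^0(X,\Omega(D)^{\otimes e_j})$ be the Hitchin base, where
the $e_j$ are the degrees of the basic invariants. Since $\sum e_j=n+r$, we have
\begin{equation}\label{eq:dimA}
\dim\sA=(n+r)\delta+r(1-g).
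\end{equation}
Let $\sW$ be the stack of triples $(P,\varphi,P_B)$ such that $(P,\varphi)\in\sH$,
the section $\Delta(\varphi)$ is non-zero with simple zeros, and $P_B$ is adapted to
$\varphi$. The proof of (1) applies to all its points, so there is a map
$\sW\to\sD\times\sA$.

We claim that the fibers of this map have dimension at most zero. Work over an
uncountable algebraically closed field, and fix one point $(P_B,\varphi)$ of the
fiber over $(P_T,f,a)$. Let $X^\circ\subset X$ be the open set where the $f_i$
generate the bundles $L_i^{-1}\otimes\Omega(D)$. By Kostant's theorem, any other
point of the fiber is uniquely isomorphic to $(P_B,\varphi)$ over $X^\circ$,
compatibly with $P_T$.

Such a point is therefore determined by its extensions across the finitely many
points $x\notin X^\circ$. After choosing trivializations near $x$, an extension is an
element of
\[
N(K_x)/N(O_x)\subset G(K_x)/G(O_x)
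\]
that lies in the affine Springer fiber of $\varphi$. Here $O_x\subset K_x$ are the
completed local ring and its fraction field. By the dimension formula of
\cite{Bez}, this affine Springer fiber has dimension at most
$\frac12\on{val}_x\Delta(\varphi)\le\frac12$. So it has countably many points. Hence
our fiber has countably many isomorphism classes of points, which proves the claim.

It follows that the preimage of $\Sigma$ in $\sW$ has dimension at most
$\dim\Sigma+\dim\sA$. By \eqref{eq:dimH} and \eqref{eq:dimA}, its generic fiber over
$\sH$ has dimension at most
\[
\dim\Sigma+(n+r)\delta+r(1-g)-(2n+r)\delta=\dim\Sigma-n\delta-r(g-1)=e(\Sigma).
\]
This completes the proof. \qed

\section{Stable maps and the Euler class}\label{s:euler}

\subsection{Statement of the theorem}\label{ss:families}

\subsubsection{Stable sections}
Let $P$ be a $D$-rigid bundle and $\Fl=P/B\to X$ its flag bundle. On $\Fl$ we have
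the tautological bundles $\fn$ and $L_i$. A \emph{stable section} is a stable map
$u:C\to\Fl$, without marked points, such that $C$ has arithmetic genus $g$ and the
composite $\pi:C\to X$ has degree one.

Such a curve $C$ is the union of a copy of $X$ and of disjoint trees $R_j$ of
rational curves, attached at distinct points $x_j\in X$. In families, $\pi$ satisfies
$R\pi_*\sO=\sO$, compatibly with base change. The restriction $u|_X$ is a reduction
$P_B$ of $P$.

The \emph{height} of $u$ is $-\deg u^*\fn$. The line bundle $\det\fn^\vee$ is ample
on the fibers of $\Fl\to X$, and by stability $u$ is non-constant on each $R_j$.
Therefore
\begin{equation}\label{eq:height}
\hgt(u|_X)\le\hgt(u),\qquad\text{with equality only if }C=X.
\end{equation}

We omit $u^*$ from the notation, and write $(-D)$ for the twist by $\pi^*\sO(-D)$.
Since $\fn\subset\pi^*\fg_P$, we have $H^0(C,\fn(-D))=0$. So for a family of stable
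sections over a base $Q$, the spaces $H^1(C_q,\fn(-D))$ form a vector bundle $\sV$
on $Q$.

\subsubsection{Whittaker families}
A \emph{Whittaker family} for $P$ over $Q$ consists of a family of stable sections
and a line subbundle $\sL\subset\sV^\vee$. We require that the map
$\sV\to\sL^\vee$ factor through the quotient of $\sV$ given by the relative $H^1$ of
$\bigoplus_iL_i(-D)$. This is a closed condition on $\sL$. We set
\[
\sK=\ker(\sV\to\sL^\vee),\qquad\text{so that}\qquad\sK^\vee=\sV^\vee/\sL .
\]

Let $q$ be a geometric point of $Q$. By Serre duality, a generator $f$ of $\sL_q$ is
a section of $\bigoplus_iL_i^{-1}\otimes K_{C_q}(D)$, where $K_{C_q}$ is the
dualizing line bundle. Its restriction $f|_X$ is a character of $u_q|_X$, with poles
bounded by $D+\sum x_j$. As a linear form, $f|_X$ is the composite of $f$ with the
map given by extension by zero,
\begin{equation}\label{eq:extzero}
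H^1\big(X,\fn(-D-\textstyle\sum x_j)\big)\to H^1(C_q,\fn(-D)).
\end{equation}
We call $q$ \emph{admissible} if $f|_X$ is either degenerate or of type $\theta$.

\begin{thm}\label{t:euler}
Let $P\in\Bun_G^\gamma$ be a $D$-rigid bundle over an algebraically closed extension
$k'$ of $k$. Let $m$ be as in \S\ref{sss:m}. After enlarging $k'$, there are a
smooth connected projective variety $Q$ and a Whittaker family for $P$ over $Q$, of
height $m$, such that:
\begin{enumerate}
\item every geometric point of $Q$ is admissible;
\item the top Chern class of $\sK$ is not numerically trivial.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{t:euler}}

\subsubsection{Step 1: deformation to a generic Higgs bundle}
Let $W'$ be the ring attached to $k'$ as $W$ is attached to $k$. Choose a connected
affine scheme $S$, smooth over $\sH_{W'}$, with a closed point lying over $(P,0)$.
Blow up this point, and let $R$ be the local ring at the generic point of the
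exceptional divisor.

Then $R$ is a discrete valuation ring whose fraction field has characteristic zero.
It carries a $D$-rigid bundle $P_R$ whose closed fiber is $P$, with scalars
extended. Over an algebraic closure $\bK$ of $\on{Frac}R$, we obtain a geometric
generic point $(P_\bK,\varphi)$ of $\sH$. We will replace $R$ by finite extensions
when needed.

\subsubsection{Step 2: a projective parameter space}
Stable maps of given genus and degree to a projective $R$-scheme form a proper Artin
stack with finite diagonal and projective coarse space
\cite[Theorem 2.8 and the discussion after it]{AO}. In particular this applies to
the stack $\overline\sM$ of stable sections of $P_R/B$ of height $m$.

Whittaker families of height $m$ are classified by a closed substack $\sZ$ of the
bundle of lines in $\sV^\vee$ over $\overline\sM$. By \cite[Theorem 2.7]{EHKV},
there is a finite surjection from a scheme onto $\overline\sM$. This scheme is
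finite over the coarse space, hence projective. Pulling back, we obtain a projective
$R$-scheme $Z$ and a finite surjection $Z\to\sZ$.

Let $\sZ^\circ\subset\sZ$ be the open substack where $C=X$ and $f$ is
non-degenerate. We record the following observation.
\begin{itemize}
\item[$(*)$] Every specialization in $\sZ$ of a point of $\sZ^\circ$ of type
$\theta$ is admissible.
\end{itemize}
Indeed, realize the specialization over a discrete valuation ring. The map $\pi$ is
an isomorphism near the generic point of the closed fiber of $X$. So
Lemma \ref{l:type}(2) applies whenever the limit $f|_X$ is non-degenerate.

\subsubsection{Step 3: a subvariety of the generic fiber}
Choose a reduction of $P_\bK$ of height $m$ that is adapted to $\varphi$ and for
which $\varphi|_\fn$ has type $\theta$. Together with the line spanned by
$\varphi|_\fn$, it gives a point $w\in\sZ^\circ(\bK)$. Let $\Sigma\subset\sD$ be the
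closure of the corresponding point $(P_T,\varphi|_\fn)$. By Lemma \ref{l:type},
every geometric point of $\Sigma$ has type $\theta$.

The map $\Bun_B\to\Bun_T$ is smooth with connected fibers. Along the component in
question, its relative dimension is $-\chi(\fn)$. So $\Bun_B\times_{\Bun_T}\Sigma$
is irreducible of dimension $\dim\Sigma-\chi(\fn)$. Its fiber over $P_\bK\in\Bun_G$
is a scheme, all of whose components have dimension at least
\[
\dim\Sigma-\chi(\fn)-(g-1)\dim G .
\]
By \eqref{eq:scale}, this scheme is stable under scaling $f$. Its quotient by
scaling is a closed subscheme of $\sZ^\circ_\bK$.

Choose an irreducible component of the quotient that contains $w$, and take its
closure in $\sZ_\bK$. Let $Q_\bK\subset Z_\bK$ be an irreducible closed subvariety
that maps onto this closure. We have $\on{rk}\sK=-\chi(\fn)+dn-1$, so
\begin{equation}\label{eq:lower}
\dim Q_\bK-\on{rk}\sK\ \geq\ e(\Sigma).
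\end{equation}
The generic point of $Q_\bK$ lies over $\sZ^\circ$ and has type $\theta$. By $(*)$,
all points of $Q_\bK$ are admissible.

\subsubsection{Step 4: the section defined by the Higgs field}
By Serre duality on $X$, the Higgs field gives linear forms
\[
H^1(C_q,\fn(-D))\to H^1(C_q,\pi^*\fg_P(-D))=H^1(X,\fg_P(-D))\xrightarrow{\ \varphi\ }\bK .
\]
These define a section of $\sV^\vee$ on $Q_\bK$. Let $\sigma$ be its image in
$\sK^\vee=\sV^\vee/\sL$. It vanishes at the points lying over $w$.

Let $q$ be any closed point where $\sigma$ vanishes. Composing with
\eqref{eq:extzero}, we find that
\[
\varphi|_\fn=c\cdot f|_X\quad\text{on }X
\]
for some constant $c$. So $u_q|_X$ is adapted to $\varphi$. By
Proposition \ref{p:higgs}(1), we have $c\neq0$ and $f|_X$ is non-degenerate. Since
$q$ is admissible, $\varphi|_\fn$ has type $\theta$. The minimality of $m$ and
\eqref{eq:height} now force $C_q=X$.

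Thus $q$ lies over $\sZ^\circ_\bK$, and hence $(P_T,\varphi|_\fn)\in\Sigma$. The
line $\sL_q$ is spanned by $\varphi|_\fn$, so the image of $q$ in $\sZ$ is
determined by the reduction. As $Q_\bK\to\sZ_\bK$ is finite,
Proposition \ref{p:higgs}(3) shows that the zero locus of $\sigma$ has dimension at
most $e(\Sigma)$.

Comparing with \eqref{eq:lower}, we see that this zero locus is non-empty and has
codimension exactly $\on{rk}\sK$. Therefore
$c_{\on{top}}(\sK^\vee)\cap[Q_\bK]$ is represented by a positive cycle
\cite[Proposition 14.1]{Fu}. If $h$ is the class of an ample line bundle on $Z$,
then
\begin{equation}\label{eq:positive}
\int_{Q_\bK}c_{\on{top}}(\sK^\vee)\,h^{e(\Sigma)}>0 .
\end{equation}

\subsubsection{Step 5: specialization}
After a finite extension of $R$, the variety $Q_\bK$ is defined over
$\on{Frac}R$. Its closure $Q_R\subset Z$ is projective and flat over $R$. All its
points are admissible, by $(*)$.

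The number \eqref{eq:positive} is preserved by specialization \cite[\S20.3]{Fu}. So
the same integral is non-zero on some irreducible component of the geometric closed
fiber of $Q_R$. Let $Q$ be a smooth projective alteration of this component
\cite{dJ}, and pull back the Whittaker family to $Q$. The integral is multiplied by
the degree of the alteration, so it remains non-zero. \qed

\part{Conservativeness of the coefficient functors}

\section{Background on coefficient functors}\label{s:coeff}

In this section we collect the elementary properties of constant terms and Whittaker
coefficients that we need. Sheaves are untwisted until \S\ref{ss:twist}.

\subsection{Definitions}

\subsubsection{}
Let $y=(P,\tau)$ be a geometric point of $\Bun_G^{D_0}$. A reduction of $P$ to a
parabolic subgroup defines a unipotent radical $\sU\subset\on{Aut}(P)$. For any
divisor $D\geq D_0$, twisting $y$ gives a map
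\[
p:\Bun_{\sU(-D)}\to\Bun_G^{D_0}.
\]
A sheaf $\sF$ is \emph{cuspidal} if $C(\Bun_{\sU(-D_0)},p^!\sF)=0$ for all $y$ and
all reductions to proper parabolic subgroups. By base change, this is the usual
condition that the $*$-constant terms of $\sF$ vanish.

\subsubsection{}
Let $P_B$ be a reduction of $P$ and $f$ a character with poles bounded by $D$. The
function $\psi_f$ is the composite
\[
\Bun_{\sN(-D)}\to\bigoplus_iH^1(X,L_i(-D))\xrightarrow{\ f\ }\bA^1 .
\]
We put
\[
\coeff^D_{y,P_B,f}(\sF)=C\big(\Bun_{\sN(-D)},\,p^!\sF\sotimes\psi_f^!(\exp)\big).
\]
For $D=D_0$ this is the functor $\coeff_{y,P_B,f}$ of the introduction.

\begin{rem}\label{r:compare}
Take $D_0=0$ and $\theta_i=s^2$, where $s$ is a rational section of
$\Omega^{1/2}$. Then $(P_T,f)$ has type $\theta$ exactly when
$P_T\simeq\check\rho(\Omega)(-D')$ for a divisor $D'$ valued in dominant coweights,
with $f$ the canonical character. In this case our functor is isomorphic, up to a
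shift, to the functor $\coeff_{D'}$ of \cite{FR}. After extension of scalars, all of
these are recovered from the functor $\coeff^{\on{enh}}$ of \emph{loc.\ cit.} So
Theorem \ref{it:main} contains \cite[Theorem A]{FR}.
\end{rem}

\begin{rem}
In (dR), extensions of $k$ are needed already for $G=\bG_m$, because a non-zero
$D$-module can have zero fibers at all $k$-points. In (\'et), the coefficients form
a constructible sheaf on the stack of triples $(y,P_B,f)$. By Lemma \ref{l:type},
the triple in Theorem \ref{it:main} can then be chosen over $k$. Verdier duality
also gives the version of the theorem with $*$-pullbacks and compactly supported
cohomology.
\end{rem}

\subsection{Vanishing lemmas}

\begin{lem}\label{l:level}
Let $D\geq D_0$.
\begin{enumerate}
\item If $\sF$ is cuspidal, then $C(\Bun_{\sU(-D)},p^!\sF)=0$ for every reduction to
a proper parabolic subgroup.
\item If the poles of $f$ are bounded by $D_0$, then $\coeff^D_{y,P_B,f}$ is a shift
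of $\coeff_{y,P_B,f}$. Otherwise it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The map $p$ factors through the smooth map
$q:\Bun_{\sU(-D)}\to\Bun_{\sU(-D_0)}$. A geometric fiber of $q$ is a torsor under
\[
H=\ker\big(\sU'(\sO_D)\to\sU'(\sO_{D_0})\big),
\]
where $\sU'$ is a twisted form of $\sU$. The group $H$ is an affine space, so
$q_*q^!$ is a shift of the identity functor. This proves (1) and the first assertion
of (2).

Now let $\sU=\sN$. On a fiber of $q$, the function $\psi_f$ is a constant plus the
composite
\[
H\to\bigoplus_iH^0\big(X,L_i(-D_0)/L_i(-D)\big)\to\bG_a ,
\]
where the second map is the residue pairing with $f$. The first map is a surjective
homomorphism whose kernel is an affine space. If the poles of $f$ are not bounded by
$D_0$, the second map is a non-zero linear form. Then $\psi_f^!(\exp)$ has no
cohomology along the fiber, while $p^!\sF$ is constant along it. The fiber principle
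gives the result.
\end{proof}

\begin{lem}\label{l:degenerate}
If $\sF$ is cuspidal and $f$ is degenerate, then $\coeff^D_{y,P_B,f}(\sF)=0$.
\end{lem}

\begin{proof}
Suppose that $f_i=0$. Let $\sU\subset\sN$ be the unipotent radical of the maximal
parabolic attached to $i$. Then $\psi_f$ factors through
\[
\Bun_{\sN(-D)}\to\Bun_{(\sN/\sU)(-D)}.
\]
Choose a point in a geometric fiber of this map, and twist $(y,P_B)$ by it. This
identifies the fiber with $\Bun_{\sU'(-D)}$, where $\sU'$ is the unipotent radical
for the twisted point. Now apply Lemma \ref{l:level}(1) and the fiber principle.
\end{proof}

\begin{lem}\label{l:hyperplane}
Let $\sF$ be cuspidal, and fix $(y,P_B)$. Suppose that
$\coeff_{y,P_B,f}(\sF)=0$ for all $f$ of type $\theta$, over all field extensions.
Let $D\geq D_0$, and let $f$ be a character with poles bounded by $D$ that is either
degenerate or of type $\theta$. Then for every scalar $a$,
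\[
C\big(\psi_f^{-1}(a),\,p^!\sF\big)=0,\qquad\text{where }\ \psi_f^{-1}(a)\subset\Bun_{\sN(-D)} .
\]
\end{lem}

\begin{proof}
Consider the sheaf $(\psi_f)_*p^!\sF$ on $\bA^1$. Up to a shift, the $!$-fiber of
its Fourier transform at a geometric point $c$ is $\coeff^D_{y,P_B,cf}(\sF)$. The
character $cf$ is degenerate or of type $\theta$. So this fiber vanishes, by
Lemmas \ref{l:level} and \ref{l:degenerate} and the hypothesis. Hence
$(\psi_f)_*p^!\sF=0$. Take the $!$-fiber at $a$.
\end{proof}

\subsection{The support of a cuspidal sheaf}

\begin{lem}\label{l:support}
For each $\gamma$ there is a quasi-compact open substack $U\subset\Bun_G^\gamma$
with the following property. If $\sF$ is cuspidal and $y=(P,\tau)$ is a geometric
point with $P\in\Bun_G^\gamma\setminus U$, then $y^!\sF=0$.
\end{lem}

\begin{proof}
By reduction theory \cite{Ha}, there is a constant $c_1$ such that every $G$-bundle
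has a reduction $P_B$ with $\deg L_i\geq-c_1$ for all $i$. Choose $c_2$ so large
that the following holds. If in addition $\deg L_i>c_2$ for some $i$, then every
positive root involving $\alpha_i$ gives a line bundle of degree greater than
$2g-2+\deg D_0$.

In that case, let $\sU$ be the unipotent radical of the maximal parabolic attached
to $i$. The graded pieces of $\sU(-D_0)$ have no $H^1$. So $\Bun_{\sU(-D_0)}$ is the
classifying stack of a connected unipotent group, and the corresponding constant
term of $\sF$ is a shift of $y^!\sF$. It follows that $y^!\sF=0$.

The remaining bundles in $\Bun_G^\gamma$ have a reduction with
$-c_1\le\deg L_i\le c_2$ for all $i$. This leaves finitely many possibilities for
the degree of $P_T$. So these bundles lie in a quasi-compact open substack.
\end{proof}

\section{Proof of the main theorems}\label{s:finale}

A non-zero sheaf has a non-zero $!$-fiber at some geometric point. So
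Theorem \ref{it:main} follows from Theorem \ref{it:sturm}, which we now prove.

\subsection{A Gysin argument}

\begin{lem}\label{l:gysin}
Let $Q$ be a smooth projective variety. Let $E\to Q$ be a smooth separated algebraic
space of finite type, with a section $s$ whose normal bundle has non-zero top Chern
class in $H^*(Q)$. Let $p:E\to\sY$ be a map to an algebraic stack such that
$p\circ s$ is constant with value $y$. If $\sF$ is a sheaf on $\sY$ with
$C(E,p^!\sF)=0$, then $y^!\sF=0$.
\end{lem}

\begin{proof}
The section $s$ is a closed embedding, say of codimension $c$. Ignoring Tate twists,
we have adjunction maps
\[
s_*\omega_Q=s_*s^!\omega_E\longrightarrow\omega_E\longrightarrow
s_*s^*\omega_E=s_*\omega_Q[2c].
\]
By the self-intersection formula, the composite is multiplication by the top Chern
class $\epsilon\in H^{2c}(Q)$ of the normal bundle, up to sign.

Apply $C(E,-\sotimes p^!\sF)$. By the projection formula and the identity
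$s^!p^!\sF=\omega_Q\otimes y^!\sF$, we get maps
\[
C(Q,\omega_Q)\otimes y^!\sF\longrightarrow C(E,p^!\sF)\longrightarrow
C(Q,\omega_Q)[2c]\otimes y^!\sF
\]
whose composite is $\pm(\epsilon\cap-)\otimes\on{id}$. The middle term is zero,
whereas $\epsilon\cap[Q]\neq0$. So $y^!\sF=0$.
\end{proof}

\subsection{Setup}\label{ss:setup}

\subsubsection{The constant $m$}
Let $U\subset\Bun_G^\gamma$ be a non-empty open substack as in
Lemma \ref{l:support}. Fix a closed embedding $G\subset GL(V)$. Since $U$ is
quasi-compact, we can choose a divisor $D\geq D_0$ of degree at least $3$ such that
\begin{equation}\label{eq:D}
\on{Hom}\big(V_{P_1},V_{P_2}(x-D)\big)=0
\qquad\text{for all }P_1,P_2\in U\text{ and }x\in X .
\end{equation}
In particular, every bundle in $U$ is $D$-rigid. Let $m$ be the integer attached to
$D$ and $\gamma$ in \S\ref{sss:m}. None of these choices involves a sheaf.

\subsubsection{}\label{sss:contra}
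Let $\sF$ be cuspidal, and let $y=(P,\tau)$ be a geometric point with
$P\in\Bun_G^\gamma$. Assume that
\begin{equation}\label{eq:hyp}
\coeff_{y,P_B,f}(\sF)=0\quad\text{whenever $\hgt(P_B)\le m$ and $f$ has type $\theta$},
\end{equation}
over all field extensions. We must show that $y^!\sF=0$.

By Lemma \ref{l:support}, we may assume that $P\in U$. Enlarge the field, and take a
Whittaker family $(C\to Q,\,u,\,\sL)$ for $P$ as in Theorem \ref{t:euler}. We will
construct from it a space $E$ to which Lemma \ref{l:gysin} applies.

\subsection{Construction of $E$}

\subsubsection{Descent from the nodal curve}\label{sss:descent}
Let $\sG=\on{Aut}(P)(-D)$, a smooth affine group scheme on $X$. The stack
$\Bun_\sG$ classifies $G$-bundles identified with $P$ along $D$. Using $\tau$, it
maps to $\Bun_G^{D_0}$. We claim that the pullback map
\begin{equation}\label{eq:open}
\pi^*:\Bun_\sG\times Q\to\Bun_{\pi^*\sG}(C/Q)
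\end{equation}
is an open embedding.

The scheme of isomorphisms between two $\sG$-torsors is affine over the curve, and
$\pi_*\sO=\sO$ universally. So \eqref{eq:open} is a monomorphism. Both sides are
smooth over $Q$, and the map is an isomorphism on tangent complexes because
$R\pi_*\sO=\sO$. So it is also \'etale, and the claim follows.

A torsor on a geometric fiber $C_q$ lies in the image of \eqref{eq:open} exactly
when it is trivial on each tree $R_j$. In that case it is the pullback of its
restriction to $X\subset C_q$.

\subsubsection{The hypersurface}
On $\Fl=P/B$ we have the tautological closed subgroup scheme $\sN$ of the pullback
of $\on{Aut}(P)$. The map $\Fl\to X$ is flat, so $\sN(-D)$ is a smooth closed
subgroup scheme of the pullback of $\sG$. Put
\[
\sN_C=u^*(\sN(-D))\subset\pi^*\sG .
\]
We form the dilatation on $\Fl$, and only then pull back, because some components of
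$C_q$ may lie over $D$.

The homomorphism $\sN_C\to\bigoplus_iL_i(-D)$ and the line bundle $\sL$ define a map
to the total space of $\sL^\vee$,
\[
\psi:\Bun_{\sN_C}(C/Q)\to\sL^\vee .
\]
At any point, the relative tangent space of the source surjects onto
$H^1(C_q,\bigoplus_iL_i(-D))$. A generator of $\sL_q$ is a non-zero linear form on
this space. So $\psi$ is smooth, and the preimage $\psi^{-1}(0)$ of the zero section
is smooth over $Q$.

\subsubsection{}
Let $E'\subset\psi^{-1}(0)$ be the open substack where the induced
$\pi^*\sG$-torsor lies in the image of \eqref{eq:open}. We obtain a map
\[
p:E'\to\Bun_\sG\to\Bun_G^{D_0}.
\]
The underlying $G$-bundles lie in $\Bun_G^\gamma$, since they are twists of $P$ by
torsors under unipotent group schemes. Let $E\subset E'$ be the open substack where
they lie in $U$.

The trivial torsor defines a section $s:Q\to E$, and $p\circ s$ is constant with
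value $y$. The relative tangent bundle of $E$ along $s$ is
$\ker(\sV\to\sL^\vee)=\sK$.

\begin{lem}\label{l:separated}
$E$ is a separated algebraic space over $Q$.
\end{lem}

\begin{proof}
We show that the diagonal of $E\to Q$ is a closed embedding. Take two points of $E$
over a $Q$-scheme $S$. Let $P_1$ and $P_2$ be the associated $G$-bundles on $X_S$,
which are identified along $D$.

Since $\sN_C$ is closed in $\pi^*\sG$, isomorphisms of $\sN_C$-torsors form a closed
subfunctor of isomorphisms of the induced $\pi^*\sG$-torsors. By
\S\ref{sss:descent}, the latter are the isomorphisms $P_1\simeq P_2$ that extend the
given one along $D$. It suffices to show that these are represented by a closed
subscheme of $S$.

By \eqref{eq:D}, the given map $V_{P_1}|_D\to V_{P_2}|_D$ has at most one extension
to $X$ after any base change. The obstruction to extending it is a section of the
relative $H^1$ of $\mathcal{H}om(V_{P_1},V_{P_2})(-D)$, and by \eqref{eq:D} this is
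a vector bundle on $S$. The same holds for the inverse map. On the closed subscheme
where both obstructions vanish, the two extensions are mutually inverse, by
uniqueness. Finally, compatibility with the $G$-structures is a closed condition.
\end{proof}

\subsection{Vanishing of the cohomology of $E$}

\begin{prop}\label{p:vanish}
Under the hypothesis \eqref{eq:hyp}, we have $C(E,p^!\sF)=0$.
\end{prop}

\begin{proof}
\emph{Step 1.} By Lemma \ref{l:support}, the $!$-restriction of $p^!\sF$ to
$E'\setminus E$ is zero. So $C(E,p^!\sF)=C(E',p^!\sF)$. By the fiber principle, it
suffices to show that $C(E'_q,p^!\sF)=0$ for each geometric point $q$ of $Q$.

Write $C_q=X\cup\bigcup_jR_j$. Let $P_B=u_q|_X$, let $f$ generate $\sL_q$, and put
$D'=D+\sum_jx_j$.

\emph{Step 2.} Consider restriction to the trees,
\[
\rho:\Bun_{\sN_C}(C_q)\to\prod_j\Bun_{\sN_C}(R_j).
\]
Let $(\sT_j)$ be a geometric point of the target, and choose a point of the fiber of
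each $\sT_j$ at $x_j$. An extension of the $\sT_j$ to $C_q$ is then the same as an
$\sN(-D)$-torsor on $X$ that is trivialized at the points $x_j$. Here $\sN$ is the
group scheme of $P_B$. Therefore
\[
\rho^{-1}\big((\sT_j)\big)\simeq\Bun_{\sN(-D')}.
\]
By the description of $f|_X$ through \eqref{eq:extzero}, the restriction of $\psi$
to this fiber is $\psi_{f|_X}$ plus a constant.

\emph{Step 3.} By \S\ref{sss:descent}, whether a torsor descends to $X$ depends only
on its image under $\rho$. When it does descend, $p$ is computed by restricting it
to $X$. So each geometric fiber of $\rho|_{E'_q}$ is either empty or of the form
\[
\psi_{f|_X}^{-1}(a)\subset\Bun_{\sN(-D')},
\]
and on it $p$ is the map of \S\ref{s:coeff} attached to $(y,P_B)$.

We have $\hgt(P_B)\le m$ by \eqref{eq:height}. Since $q$ is admissible, $f|_X$ is
degenerate or of type $\theta$. By \eqref{eq:hyp} and Lemma \ref{l:hyperplane}, the
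sheaf $p^!\sF$ has no cohomology along this fiber. The fiber principle gives
$C(E'_q,p^!\sF)=0$.
\end{proof}

\subsubsection{Conclusion}
By Theorem \ref{t:euler}, the top Chern class of $\sK$ is non-zero in $H^*(Q)$.
Lemma \ref{l:separated} and Proposition \ref{p:vanish} supply the other hypotheses
of Lemma \ref{l:gysin}. Hence $y^!\sF=0$. This proves Theorems \ref{it:sturm} and
\ref{it:main} for untwisted sheaves. \qed

\subsection{Twisted sheaves}\label{ss:twist}

\subsubsection{}
Let $V_1,\dots,V_b$ be representations of $G$. Let
$\widetilde{\Bun}\to\Bun_G^{D_0}$ be the $\bG_m^b$-torsor defined by the lines
$\det R\Gamma(X,V_{j,P})$. A \emph{twisted sheaf} is a sheaf on $\widetilde{\Bun}$
that is equivariant against a fixed Kummer sheaf on $\bG_m^b$. In (dR), the
exponents of the Kummer sheaf may be arbitrary elements of $k$. Every invariant
symmetric form on $\fg$ is a linear combination of trace forms, so all Kac--Moody
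levels arise in this way.

\subsubsection{}
Each $V_j$ has a filtration that is stable under a given parabolic subgroup, with
the unipotent radical acting trivially on the graded pieces. So twisting $P$ by a
$\sU$-torsor does not change the determinant lines. A lift of $y$ to
$\widetilde{\Bun}$ therefore determines a lift of each map
$p:\Bun_{\sU(-D)}\to\Bun_G^{D_0}$.

By \S\ref{ss:dil}, invertible functions on $\Bun_{\sU(-D)}$ are constant. So any two
lifts of $p$ differ by a constant element of $\bG_m^b$, and they give isomorphic
pullbacks of a twisted sheaf. Constant terms and coefficients are thus defined, and
the proofs of \S\ref{s:coeff} apply unchanged.

\subsubsection{}
It remains to lift $p:E'\to\Bun_G^{D_0}$. Since $R\pi_*\sO=\sO$, determinant lines
may be computed after pullback to $C$. On $C$ we use the filtrations defined by $u$.
They identify the determinant lines at any point of $E'$ with those of $P$. This
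gives a lift of $p$ that is constant along $s$.

In the proof of Proposition \ref{p:vanish}, consider a fiber of $\rho$ on which the
torsors descend. The same identification of lines is defined on this whole fiber
$\Bun_{\sN(-D')}$, so it differs by a constant from the one just used to define the
coefficients. The proposition therefore holds for twisted sheaves. Applying
Lemma \ref{l:gysin} with $\sY=\widetilde{\Bun}$ proves Theorems \ref{it:sturm} and
\ref{it:main} in general. \qed

\subsection{Proof of Corollary \ref{ic:ext}}

Let $\sF\neq0$. Consider the standard parabolic subgroups, including $G$, for which
some constant term $C(\Bun_{\sU(-D_0)},p^!\sF)$ is non-zero. The group $G$ is one of
them, since its constant terms are the fibers of $\sF$. Choose a minimal one, with
Levi quotient $M$, together with a point $y$ and a reduction whose constant term is
non-zero.

Let $\sP\subset\on{Aut}(P)$ be the corresponding parabolic group scheme. Pull $\sF$
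back to $\Bun_{\sP(-D_0)}$, and push it forward along
\[
\Bun_{\sP(-D_0)}\to\Bun_{(\sP/\sU)(-D_0)}\simeq\Bun_M^{D_0}.
\]
Call the result $\sF_M$. If $\sF$ is twisted, then $\sF_M$ is twisted by the
restrictions of the $V_j$ to $M$.

By base change, the fibers of $\sF_M$ are constant terms of $\sF$ along the chosen
parabolic, so $\sF_M\neq0$. Its constant terms along proper parabolics of $M$ are
constant terms of $\sF$ along smaller parabolics. So $\sF_M$ is cuspidal, by
minimality.

By Theorem \ref{it:main} for $M$, some Whittaker coefficient of $\sF_M$ is non-zero.
By base change again, this is a coefficient of $\sF$, for the character obtained by
setting $f_i=0$ for the simple roots outside $M$. \qed

\end{document}
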